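# The Curie temperature of a diluted Heisenberg ferromagnet and the accuracy of the local RPA

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the self-consistent local random phase approximation (RPA) for diluted magnetic semiconductors, and the classical Heisenberg model that it approximates, for ferromagnetic exchange $J(r)$. The local RPA is a resistor-network equation with a unique solution in any positive field. For every decreasing $J$ we give its Curie temperature in closed form, up to a universal factor in the concentration $x$. We then prove that, as $x\to0$, both this temperature and the exact one are set by $J$ at the percolation distance. The two agree up to a bounded factor and an arbitrarily small relative change of $x$.

---

Estimates of the Curie temperature of (Ga,Mn)As or (Ga,Mn)N depend strongly on how the random Heisenberg model for the Mn spins is solved. Mean-field theories give values that are much too high. Bouzerar, Ziman and Kudrnovský [1] kept the disorder exactly and treated the transverse fluctuations in a local RPA; a related scheme is that of Ref. [2]. Their results agree with measurements on annealed samples and with Monte Carlo simulations [3], and the method has been widely used since [4]. The evidence for it is numerical. We know of no proof that its equations have a unique solution, and of no control of its error in a diluted magnet.

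The exact model is also incompletely understood. Percolation arguments [5] predict that at low concentration $T_c$ is set by the exchange at the percolation distance. A proof requires long-range order of a continuous spin in a disordered medium, where infrared bounds [6] are unavailable. For XY spins, Garban and Spencer [7] found a substitute, which has been applied to diluted lattices [8]. Their comparison inequality is not available for Heisenberg spins. Order in the quantum Heisenberg ferromagnet was proved recently for the undiluted lattice [9].

In this paper we determine both Curie temperatures in the dilute limit. The host is a three-dimensional Bravais lattice, for example fcc, with unit volume per site. Each site independently carries a unit vector $\mathbf S_i$ with probability $x$, and

$$H=-\sum_{i\ne j}J_{ij}\,\mathbf S_i\cdot\mathbf S_j-h\sum_iS_i^1 .$$

Here $J_{ij}=J(\mathbf r_i-\mathbf r_j)\ge0$ is summable. We set $k_B=1$, $K_{ij}=2J_{ij}/T$ and $b=h/T$.

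Let $T_R$ be the Curie temperature of the local RPA in the infinite crystal, defined precisely below. Let $T_H$ be that of the Heisenberg model. To define it, take $h=0$ and freeze the spins outside a finite sample along $\mathbf e_1$. Then $T_H$ is the supremum of the temperatures at which, with positive probability, some $\langle S_i^1\rangle$ fails to vanish along some exhausting sequence of samples. Let $r_c\approx0.87$ be the connection distance at which Poisson points of unit density percolate.

We prove two results. *Suppose that $J(r)>0$ is nonincreasing in the distance $r$, and that $r^\alpha J(r)$ is nonincreasing at large $r$ for some $\alpha>3$. For each $\delta\in(0,r_c)$ there is a constant $C$ such that, for all small $x$,*

$$C^{-1}J\big((r_c+\delta)x^{-1/3}\big)\;\le\;T_R,\ T_H\;\le\;C\,J\big((r_c-\delta)x^{-1/3}\big).\tag{1}$$

The second result holds at all concentrations. Define

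$$\Theta(x)=\sup\Big\{T:\ x\sum_{\mathbf r\neq0}\min\Big(1,\frac{2J(\mathbf r)}{3T}\Big)\ge1\Big\},$$

with $\Theta=0$ if the set is empty. *There is a constant $c>0$, depending only on the host lattice, such that for every nonincreasing $J\ge0$ and every $x\in(0,1]$,*

$$\Theta(cx)\le T_R(x)\le\Theta(x),\qquad T_H(x)\le6\,\Theta(x).\tag{2}$$

Without the minimum, $\Theta$ would be the virtual-crystal value $T^{\rm VCA}=\frac23x\sum_{\mathbf r}J(\mathbf r)$.

The derivation has three stages. We first solve the RPA equations and bound both temperatures from above. We then construct well-separated paths through the impurity network. Finally, we use these paths to obtain the lower bounds, first for $T_R$ and then for $T_H$. Unspecified constants $C,c$ may change from line to line.

We begin with the RPA. For classical spins its equations are [1,10]

$$m_i=\mathcal L(1/\varphi_i),\qquad\varphi_i=T(\mathcal H^{-1})_{ii},\qquad\mathcal H_{ij}=\Big(h+2\sum_lJ_{il}m_l\Big)\delta_{ij}-2m_iJ_{ij},$$

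where $\mathcal L(y)=\coth y-1/y$. The matrix $\mathcal H_{ij}m_j/T$ is the Laplacian of an electrical network, with conductances $K_{ij}m_im_j$ between impurities and $bm_i$ to the ground. Hence $\varphi_i=m_i/\mathcal C_i$, where

$$\mathcal C_i(m)=\inf_{f_i=1}\Big[\sum_{j<l}K_{jl}m_jm_l(f_j-f_l)^2+b\sum_jm_jf_j^2\Big]$$

is the effective conductance from $i$ to the ground. The infimum is over finitely supported $f$. The RPA thus reads

$$\Psi(m_i)=\mathcal C_i(m),\qquad\Psi(m)=m\,\mathcal L^{-1}(m).\tag{3}$$

The "Ising-like" mean-field theory of Ref. [1] results from using only the trial function $f_j=\delta_{ij}$.

For $b>0$, Eq. (3) has exactly one positive solution, on any finite or infinite set of impurities. To see this, put $\Phi(m)_i=\Psi^{-1}(\mathcal C_i(m))$. This map is increasing. Since $\mathcal C_i\ge bm_i$, it preserves the set $\mathcal L(b)\le m_i\le1$, which contains every positive solution.

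Use the distance $\sup_i|\ln(m_i/m_i')|$ on this set [11]. Then $\ln\mathcal C_i$ is 2-Lipschitz. The function $\mathcal L(y)/y=\sum_{n\ge1}2/(y^2+n^2\pi^2)$ decreases strictly from $1/3$. Consequently $\Psi(m)/m^2$ increases from 3, and

$$\frac{d\ln\Psi}{d\ln m}=1+\frac{\mathcal L(y)}{y\mathcal L'(y)},\qquad y=\mathcal L^{-1}(m),$$

is bounded away from 2 for $y\ge b$. So $\Phi$ is a strict contraction. Iteration converges to the solution at a geometric rate independent of the sample size.

Moreover, any $v\ge0$ with $v\le\Phi(v)$ lies below the solution, as follows by iterating from $\max(v,\mathcal L(b))$. In particular the solution decreases as $b\downarrow0$. Infima commute with decreasing limits, so the limit $m^0$ solves (3) at $b=0$. It also lies above every zero-field subsolution.

We define $T_R$ as the supremum of the temperatures with $m^0\not\equiv0$. Then

$$T_R=\frac23\,\sup_\lambda\ \inf_{i:\lambda_i>0}\frac{C_i[\lambda]}{\lambda_i^2},\qquad C_i[\lambda]=\inf_{f_i=1}\sum_{j<l}J_{jl}\lambda_j\lambda_l(f_j-f_l)^2,\tag{4}$$

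where $\lambda\ge0$ is bounded and not identically zero. Indeed, $\lambda=m^0$ gives "$\le$", because $\Psi(m)\ge3m^2$. Conversely, if the infimum exceeds $3T/2$, a small multiple of $\lambda$ is a subsolution.

If the ratio in (4) is the same at all sites, one recovers the formula $T_c=\frac23\overline{1/F_i}$ of Ref. [1], with $F_i=\lambda_i/C_i[\lambda]$ and $\bar\lambda=1$. Equation (4) shows that every trial $\lambda$ gives a lower bound and that $T_R$ increases with $x$ and with each coupling. By ergodicity, $T_R$ is almost surely constant.

We next derive the upper bounds. Let $B$ be any finite symmetric set of lattice vectors, and join two impurities when their displacement is in $B$. Let $\chi_B$ be the mean size of the cluster of an impurity. If it is finite, then

$$T_R\le\tfrac23\,x\chi_B\sum_{\mathbf r\notin B}J(\mathbf r),\qquad T_H\le4\,x\chi_B\sum_{\mathbf r\notin B}J(\mathbf r).\tag{5}$$

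For $T_R$, put $\Lambda_i=(b+\sum_jK_{ij}m_j)/m_i$ and $G=(\Lambda-K)^{-1}$. Then $m_i=b\sum_jG_{ij}$, and $G$ is a convergent sum over walks with positive weights. By (3), $G_{ii}=m_i^2/\mathcal C_i\le1/3$. Since $G$ is positive definite, all its entries are at most $1/3$.

Cut each walk at its last visit to the cluster of its starting point, and repeat this on the remainder. This gives

$$m_i\le\frac b3\sum_{n\ge0}\ \sum\ \prod_{t=1}^n\frac{K_{k_{t-1}l_t}}3 .$$

The inner sum runs over $l_0=i,k_0,l_1,k_1,\dots,l_n,k_n$, where $l_t$ and $k_t$ share a cluster and the $n+1$ clusters are distinct. Average this conditionally on $i$ being occupied. By the van den Berg–Kesten inequality [12], the result is at most

$$\frac{b\chi_B}3\sum_{n\ge0}\Big(\frac{x\chi_B}3\sum_{\mathbf r\notin B}K(\mathbf r)\Big)^n .$$

Above the temperature in (5), this tends to zero with $b$.

For $T_H$, condition on $S^2$ and $S^3$. The signs of $S^1$ form an Ising model with couplings at most $K_{ij}$. Thus $\langle S_i^1\rangle$ is at most the probability of reaching the frozen spins in independent bond percolation with probabilities $1-e^{-2K_{ij}}\le2K_{ij}$ [13]. Declare the bonds in $B$ open. The same decomposition, with $2K$ in place of $K/3$, shows that the mean cluster size is finite above the second bound in (5).

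Taking $B=\emptyset$ gives $T_R\le T^{\rm VCA}$, as observed in Ref. [1]. The choices $B=\{K\ge3\}$ and $B=\{2K\ge1\}$, together with $\chi_B\le(1-x|B|)^{-1}$, give the upper bounds in (2). The couplings inside $B$ do not appear in (5). However strong the near-neighbour exchange may be, it therefore cannot raise $T_c$ beyond this bound while it does not percolate. This is the mechanism proposed in Ref. [1] for (Ga,Mn)N.

For the dilute limit, take a Poisson process of density $-\ln(1-x)$, and occupy a site when its Wigner–Seitz cell contains a point. This reproduces the impurity distribution and moves each point by a bounded distance. Let $B$ be the ball of radius $\rho=(r_c-\delta)x^{-1/3}$. For small $x$, $\chi_B$ is bounded by the mean cluster size of a fixed subcritical continuum percolation, which is finite [14]. Also $x\sum_{r>\rho}J(r)\le Cx\rho^3J(\rho)$. The upper bounds in (1) follow.

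The lower bounds need paths that rarely meet. Such paths were introduced in Ref. [15]; here they must also avoid obstacles. Divide space into cubic *cells*, which are the cubes of level 0. A cube of level $j+1$ consists of $L_j^3$ cubes of level $j$, its children. We take $L_j=2^jL$, with $L$ a large absolute constant. The grids are placed so that the cubes containing the origin exhaust space.

Call a set $Y$ of cells *sparse* if it has at most $2^j$ cells in every cube of level $j$, for all $j$. Suppose that cells are marked at random, and mark a cube when at least two of its children are marked. We shall use the following fact twice, with $p_0=\frac14(2L)^{-6}$:

$$\begin{gathered}\text{if }P(\text{all cells of }Y\text{ are marked})\le p_0^{|Y|}\text{ for every sparse }Y,\\ \text{then a given cell lies in no marked cube with probability at least }\tfrac12 .\end{gathered}\tag{6}$$

Indeed, a marked cube of level $k$ contains a binary tree of $2^k$ marked cells, and these form a sparse set. The number of such trees is at most $\prod_{j<k}L_j^{6\cdot2^{k-1-j}}\le(2L)^{6\cdot2^k}$. Finally, $\sum_k4^{-2^k}<1/2$.

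Now fix a cube $Q$ of level $n\ge1$ and one of its faces. Suppose that $Q$ is declared *usable*, and that all but at most two children of each usable cube are usable. Descendants of unusable cubes are unusable. For each usable cell $z$ we construct a random self-avoiding path of usable cells from $z$ to the chosen face. Let $I(z,z')$ count the cells common to independent paths from $z$ and $z'$. We claim that there are absolute constants $C,\tau_0$ such that

$$\sum_{z\in Y}\big(E\,e^{\tau I(z,z')}-1\big)\le C\tau\qquad(0\le\tau\le\tau_0)\tag{7}$$

for every usable $z'$ and every sparse set $Y$ of usable cells.

The path is built by refinement, starting with the single cube $\gamma^n=Q$. Given a path $\gamma^{j+1}$ of cubes of level $j+1$, make the following independent choices.

1. On each face crossed, including the final one, choose a crossing position uniformly. Exclude positions that have a transverse coordinate in common with an unusable child of the adjoining cubes.
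2. In each cube except the first, choose a child $w$ uniformly among those with no coordinate in common with an unusable child.

Join the entry and the exit to $w$, moving first perpendicular to the face and then along the other two axes. These routes use only usable children. In the first cube, take a shortest usable route from the child containing $z$ to the exit. Erasing loops gives $\gamma^j$.

There is an absolute constant $C_1$ such that $\gamma^j$ has at most $C_1L_j$ children in each cube. Except in the first cube, it visits a given child with conditional probability at most $C_1/L_j^2$. We take $L\ge32C_1^2$.

Let $\gamma'$ be the independent path from $z'$, and put $I_j=|\gamma^j\cap\gamma'^j|$. Let $\chi_j=1$ if $\gamma'^j$ visits the cube of level $j$ containing $z$, and $\chi_j=0$ otherwise. Condition on $\gamma'$ and $\gamma^{j+1}$. Each common cube contributes at most $C_1L_j$ to $I_j$. Unless it is the first cube of $\gamma^{j+1}$, its mean contribution is at most $C_1^2/L_j$. The contributions of alternate cubes along $\gamma^{j+1}$ are independent. The Cauchy–Schwarz inequality and $e^u\le1+2u$ on $[0,1]$ therefore give

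$$E\big[e^{\tau_jI_j}\mid\gamma',\gamma^{j+1}\big]\le\exp\big(\tau_{j+1}I_{j+1}+C_1L_j\tau_j\chi_{j+1}\big),\qquad\tau_{j+1}=\frac{2C_1^2}{L_j}\tau_j,$$

provided $2C_1L_j\tau_j\le1$. Start this recursion with the value $\tau$ at level 0. Then $L_j\tau_j\le8^{-j}L\tau$, and $I_n=\chi_n=1$. Iteration gives, for small $\tau$,

$$E\,e^{\tau I}-1\le C\tau\sum_{j\ge1}8^{-j}P(\chi_j=1).$$

Let $l$ be the lowest level at which $z$ and $z'$ share a cube. Below level $l$, the cubes containing $z$ are not first cubes of $\gamma'$. Hence $P(\chi_j=1)\le8^{-(l-1-j)}$ for $j<l$, and the last sum is at most $C4^{-l}$. At most $2^l$ cells of $Y$ have a given $l$, which proves (7).

The same bounds on the contributions give $EI_j\le(C_1^2/L_j)EI_{j+1}+C_1L_j$, and so

$$EI_k\le CL_k .\tag{8}$$

We now bound $T_R$ from below. In both applications some cells will be called *broken*, with the hypothesis of (6) satisfied. Let $R$ be the set of cells lying in no broken cube. With probability at least $1/2$ it contains the origin, and we work on this event.

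Let $g$ be finitely supported on $R$. Write $\mathcal E_\rho(g)=\sum(g_z-g_{z'})^2$, the sum being over pairs in $R$ at sup-distance at most $\rho$, in cell units. Then

$$g_z^2\le C\rho^{-3}\mathcal E_\rho(g)\qquad(z\in R,\ \rho\ge1).\tag{9}$$

To prove this, call a cube usable if it meets $R$. A usable cube $q$ of level $k$ and side $s_k$ contains at least $s_k^3\prod_j(1-L_j^{-3})\ge s_k^3/2$ cells of $R$. Let $\bar g_q$ be the average of $g$ over them. Telescope $\bar g$ along a random path of level $k$ from $q$ to a distant face, and average over the path. The Cauchy–Schwarz inequality and (8) give

$$\bar g_q^{\,2}\le CL_k\sum_{\text{adjacent}}(\bar g_{q'}-\bar g_{q''})^2 .$$

The case $k=0$ proves (9) for $\rho<2$. Otherwise choose $k$ with $2s_k\le\rho<2s_{k+1}$. Adjacent cubes of level $k$ are then within range of each other, so

$$\bar g_q^{\,2}\le CL_ks_k^{-6}\mathcal E_\rho\le C\rho^{-3}\mathcal E_\rho .$$

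The last step uses $L_k^4\le L^4s_k^3$.

Inside the cube of level $k+1$ containing $z$, take a box of $t^3$ children containing $z$, where $t=\min(\lfloor\rho/s_k\rfloor,L_k)$. At most one of these children is unusable. The box thus contains at least $c\rho^3$ cells of $R$, all within distance $\rho$ of $z$. The average of $g$ over them is a convex combination of the $\bar g_q$, and it differs from $g_z$ by at most $C(\mathcal E_\rho/\rho^3)^{1/2}$. This proves (9).

For the lower bound in (2), take cells of side $a=(n_0/x)^{1/3}$. Call a cell broken if it contains no impurity. For a large constant $n_0$, (6) applies. Keep one impurity in each cell of $R$, and set $\lambda=1$ on these impurities and $\lambda=0$ elsewhere.

With $j_m=J(4\cdot2^ma)$, the quadratic form in (4) is at least $\sum_{m\ge0}(j_m-j_{m+1})\mathcal E_{2^m}$. Equations (4) and (9) give

$$T_R\ge c_1\sum_{m\ge0}j_m8^m\ge c_2\,x\sum_{r>4a}J(r).$$

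If $T<\Theta(cx)$, then

$$\frac1c\le Cn_0+\frac{2x}{3T}\sum_{r>4a}J(r).$$

For sufficiently small $c$ these two inequalities imply $T\le T_R$. This completes (2).

For (1) we choose different cells. Use the Poisson coupling, rescale to unit density, and join points at distance at most $r_c+\delta/2$. Take cells of side $M$. Call a cell unbroken if the following three conditions hold.

1. Its points include a cluster of diameter at least $M/2$.
2. The points in the surrounding block of 27 cells have only one such cluster.
3. That block contains at most $N$ points.

In the supercritical phase, the probability of this event is arbitrarily close to 1 for large $M$ and $N$ [14]. Any set $Y$ contains at least $|Y|/27$ cells whose events are independent. Thus (6) applies, with $M$ and $N$ depending only on $\delta$.

For $z\in R$, choose an impurity $i_z$ corresponding to a point in the large cluster of $z$. Adjacent cells of $R$ have their chosen impurities joined by a simple path, which we call a *link*. For small $x$, a link consists of at most $N$ bonds, each of length at most

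$$\rho=(r_c+\delta)x^{-1/3}.$$

Each bond belongs to a bounded number of links.

Set $\lambda=1$ on the links and $\lambda=0$ elsewhere. Apply (9) at range 1 to $g_z=f_{i_z}$, and use Cauchy–Schwarz along the links. This gives $C_i[\lambda]\ge cJ(\rho)$ at every site of every link. By (4), $T_R\ge cJ(\rho)$, which is the lower bound on $T_R$ in (1).

We now turn to the exact model. We show that it orders as soon as $K_0=2J(\rho)/T$ exceeds a constant depending only on $\delta$. All the other couplings are retained throughout.

Given the components $S_i^3$, the transverse angles form an XY model with couplings $K_{ij}u_iu_j$, where $u_i=\sqrt{1-(S_i^3)^2}$. The difficulty is that spins near the poles could cut this XY network. We control them by induction on the applied fields. The idea of testing a sparse set after pinning it is adapted from the quantum proof in Ref. [9].

Two tools are needed. The first is the vector Lee–Yang theorem [16]: the partition function of a finite Heisenberg ferromagnet in complex fields $(h_i^1,h_i^2,0)$ does not vanish if $\mathrm{Re}(h_i^1\pm ih_i^2)>0$ at every site.

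The second is the bound of Garban and Spencer [7], in the following form. Consider a finite XY ferromagnet with couplings $\kappa_e$ and a ground vertex of angle zero. Let $\gamma,\gamma'$ be independent copies of a random path from a vertex $o$ to the ground. The path must repeat no edge and use only edges with $\kappa_e\ge2$. Then

$$\langle\cos\theta_o\rangle\ge\frac1W,\qquad W=E\exp\sum_{e\in\gamma\cap\gamma'}\frac4{\kappa_e}.\tag{10}$$

We recall the proof. Draw uniform hidden angles $\theta^*$, with $\theta^*=0$ at the ground. Observe $U_e=e^{i(\theta_i^*-\theta_j^*+\omega_e)}$, where the $\omega_e$ are independent with densities proportional to $e^{\kappa_e\cos\omega}$. Their means satisfy $t_e=Ee^{i\omega_e}\ge1-1/\kappa_e$ [17].

The path average $X=E_\gamma\prod_{e\in\gamma}(U_e/t_e)$ satisfies $E[Xe^{-i\theta_o^*}]=1$ and $E|X|^2\le W$. By Cauchy–Schwarz, the posterior mean obeys

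$$\frac1W\le E\,|\langle e^{i\theta_o}\rangle_U|^2=E\,\langle\cos(\theta_o-\theta_o^*)\rangle_U .$$

The last correlation is that of an XY model with the same coupling strengths and shifted phases. It is at most the ferromagnetic one [18], which proves (10).

Fix the impurity configuration and a large cube $Q$ containing the origin cell. Let $V$ be the set of impurities in $Q$ more than two cell sides from its boundary. Freeze all other spins along $\mathbf e_1$.

The *skeleton* of $z\in R$ is the set of impurities on its links, and has at most $6N+1$ sites. Call a cell $z\in R\cap Q$ *polar* if its skeleton contains a spin with $|S^3|>1-\varepsilon$. Extend this marking to cubes as before. A subcube of $Q$ is now usable if it meets $R$ and lies in no polar subcube of $Q$. A usable cube has at most one broken and one polar child, so (7) applies. On the skeleton of a usable cell, $u_i\ge\sqrt\varepsilon$.

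Allow arbitrary additional dimensionless fields $b_i\ge b>0$ along $\mathbf e_1$. Define

$$p(b)=\sup\ P\big(|S_{t_z}^3|>1-\varepsilon\ \text{ for all }z\in Y\big)^{1/|Y|}.$$

The supremum is over these fields, over nonempty sparse $Y\subset R\cap Q$, and over choices of a site $t_z$ in each skeleton. Repeated sites are allowed. Put $p_1=p_0/(6N+1)$. For suitable $\varepsilon$ and large $K_0$ we shall prove

$$p(b)\le p_1\quad\Longrightarrow\quad p(b)\le p_1/2 .\tag{11}$$

Fix the fields, $Y$ and the $t_z$. We may assume that no $t_z$ is frozen, since otherwise the probability vanishes. For each $z\in Y$, add a probe field $\mu(\cos\theta,\sin\theta,0)$ at $t_z$. Let $Z(\theta)$ be the resulting partition function, and let

$$\sigma=-\partial_\theta^2\ln Z\big|_{\theta=0}$$

be its stiffness.

The function $Z$ is entire in $y=\cos\theta$, of order at most $1/2$. Rotate all spins by $-\theta/2$. The combinations $h_i^1\pm ih_i^2$ become positive combinations of $e^{\pm i\theta/2}$, and have positive real part when $|\mathrm{Re}\,\theta|<\pi$. By the Lee–Yang theorem, all zeros in $y$ therefore lie in $(-\infty,-1]$. Hadamard factorization shows that $\ln Z$ is concave for $-1<y\le1$. Hence

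$$Z(\pi/2)\le e^{-\sigma}Z(0).$$

By rotation about $\mathbf e_1$, the system without the probe satisfies

$$\Big\langle e^{\mu\sum_zS_{t_z}^3}\Big\rangle\le e^{\mu|Y|}\frac{Z(\pi/2)}{Z(0)}\le e^{\mu|Y|-\sigma}.$$

Inserting arbitrary signs in the exponent cannot increase the left side. This is because, given $S^1$ and $S^2$, the signs of $S^3$ form an Ising ferromagnet, whose moments are nonnegative. Markov's inequality and a sum over signs now give

$$P\big(|S_{t_z}^3|>1-\varepsilon\ \text{ for all }z\in Y\big)\le2^{|Y|}e^{\mu\varepsilon|Y|-\sigma}.\tag{12}$$

It remains to bound the stiffness. Conditioning on $S^3$ gives $Z(\theta)/Z(0)=E\,\phi_u(\theta)$, where $\phi_u$ is the corresponding ratio for the XY model. The expectation is taken with the probe at $\theta=0$. Thus $\sigma=E\sigma_u$, with $\sigma_u=-\phi_u''(0)$; the same identity is used in Ref. [19].

With the probe at $\theta=0$, the fields are still along $\mathbf e_1$ and at least $b$. The hypothesis of (11) therefore applies to this measure. A union bound over the sites $t_z$ verifies the hypothesis of (6) for polar cells. Consequently the number $\nu$ of usable cells in $Y$ satisfies

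$$E\nu\ge|Y|/2 .$$

Fix $S^3$ with $\nu\ge1$. Regard the probe direction as an extra XY spin $o$, whose angle then has density proportional to $\phi_u$. For usable $z$, its edge to $t_z$ has strength at least $\mu'=\mu\sqrt\varepsilon$.

Split each bond on a link into a bounded number of equal parallel copies. Assign one copy to each link through the bond, and one to each cell whose skeleton contains it. This leaves the XY model unchanged. The copies used below have strength at least $\kappa=c\varepsilon K_0$.

Construct a path from $o$ as follows. Choose a usable $z\in Y$ uniformly and go to $t_z$. Continue to $i_z$, using the copies assigned to $z$. Then follow the links along the random cell path, and stop at the first frozen spin. No edge is repeated. Two such paths share at most $2NI(z,z')$ bond copies, and they share a probe edge only when $z=z'$.

Put $\tau=8N/\kappa$. Assume $\mu'\ge2$, $\kappa\ge2$ and $\tau\le\min(\tau_0,1/\mu')$. Equations (7) and (10) give

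$$\langle1-\cos\theta_o\rangle\le W-1\le\frac{C(\tau+1/\mu')}{\nu}\le\frac{2C}{\mu'\nu},\tag{13}$$

with an absolute constant $C$.

On the other hand, expansion of the XY Boltzmann factors shows that $\phi_u$ has nonnegative Fourier coefficients. Hence

$$1-\tfrac12\sigma_u\theta^2\le\phi_u(\theta)\le1 .$$

The density of $\theta_o$ is therefore at most $\sqrt{1+\sigma_u}$, which forces $\langle1-\cos\theta_o\rangle\ge c/(1+\sigma_u)$. Comparison with (13) yields $1+\sigma_u\ge c\mu'\nu$. This also holds trivially when $\nu=0$. Averaging gives

$$\sigma\ge c_3\sqrt\varepsilon\,\mu|Y|-1,$$

with $c_3$ absolute.

We choose the parameters in the following order.

1. Take $\varepsilon$ so small that $c_3\sqrt\varepsilon\ge2\varepsilon$.
2. Take $\mu$ so large that $\mu'\ge2$ and $2e^{1-\mu\varepsilon}\le p_1/2$.
3. Take $K_0$ large enough to meet the conditions on $\kappa$ and $\tau$.

Then (12) proves (11). None of these choices depends on $Q$, on $x$ or on the remaining couplings.

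In a fixed sample, $p(b)\to0$ as $b\to\infty$. Changing every field by $\eta$ changes probabilities by a factor of at most $e^{2\eta|V|}$, so

$$p(b-\eta)\le e^{2\eta|V|}p(b).$$

Lower $b$ in steps for which this factor is at most 2, applying (11) after each step. We obtain $p(b)\le p_1/2$ for all $b>0$. By continuity, the same probability bounds hold with no additional field.

Equation (6) now shows that the origin cell is usable with probability at least $1/2$. On this event, apply (10) to paths starting at its chosen impurity $i_0$. This gives $\langle\cos\theta_{i_0}\rangle\ge1/(1+C\tau)\ge1/2$, after increasing $K_0$ if necessary. On the complementary event the XY correlation is nonnegative. Thus

$$\langle S_{i_0}^1\rangle\ge\sqrt\varepsilon/4,$$

uniformly in $Q$, at every temperature $T\le cJ(\rho)$. This completes the proof of (1).

Equation (1) compares the approximation directly with the model. For each $\eta\in(0,1)$ there is a constant $C$ such that, for small $x$,

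$$C^{-1}\,T_R\big((1-\eta)x\big)\le T_H(x)\le C\,T_R\big((1+\eta)x\big).$$

For damped exchange $J\propto r^{-\beta}e^{-r/\xi}$ with $\beta\ge0$, it gives

$$\lim_{x\to0}x^{1/3}\ln T_H=\lim_{x\to0}x^{1/3}\ln T_R=-\frac{r_c}{\xi}.$$

This is the law predicted in Ref. [5]. For $J\propto r^{-\alpha}$ with $\alpha>3$, both temperatures are of order $x^{\alpha/3}$. In either case the virtual-crystal estimate, which is linear in $x$, is too large by a factor that diverges as $x\to0$.

In conclusion, the local RPA is a well-posed network problem. Its Curie temperature is given by the variational formula (4) and, up to a universal factor in concentration, by the explicit function $\Theta$. In the dilute limit it reproduces the percolation law of the exact classical Heisenberg model.

These results have limits. They require nonnegative exchange, so they do not cover the frustration found at strong compensation. The lower bound on $T_H$ is proved only for small $x$, and the constants are too crude to replace numerical work at a few percent of Mn. Finally, $T_R$ is defined by removing the field in the infinite crystal. We have not proved that a finite-sample calculation with the Goldstone mode omitted converges to it.

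---

[1] G. Bouzerar, T. Ziman and J. Kudrnovský, cond-mat/0405322; Europhys. Lett. **69**, 812 (2005).

[2] S. Hilbert and W. Nolting, cond-mat/0408039.

[3] L. Bergqvist *et al.*, Phys. Rev. Lett. **93**, 137202 (2004); K. Sato *et al.*, Phys. Rev. B **70**, 201202 (2004).

[4] A. Chakraborty and G. Bouzerar, arXiv:1003.2077. For a review see arXiv:1511.02127.

[5] I. Ya. Korenblit, E. F. Shender and B. I. Shklovskii, Phys. Lett. A **46**, 275 (1973); A. Kaminski and S. Das Sarma, Phys. Rev. Lett. **88**, 247202 (2002).

[6] J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. **50**, 79 (1976).

[7] C. Garban and T. Spencer, J. Math. Phys. **63**, 093302 (2022). The path estimator comes from E. Abbe, L. Massoulié, A. Montanari, A. Sly and N. Srivastava, Math. Stat. Learn. **1**, 227 (2018).

[8] P. Dario and C. Garban, arXiv:2311.16546; Y. R. Pei, arXiv:2609.14201.

[9] OpenAI, *Spontaneous magnetization in the quantum Heisenberg ferromagnet*, preprint (2026), github.com/openai/math. See also A. Klippel, arXiv:2612.42698.

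[10] H. B. Callen, Phys. Rev. **130**, 890 (1963).

[11] A. C. Thompson, Proc. Amer. Math. Soc. **14**, 438 (1963).

[12] J. van den Berg and H. Kesten, J. Appl. Probab. **22**, 556 (1985). Path bounds of this kind go back to M. E. Fisher, Phys. Rev. **162**, 480 (1967).

[13] G. Grimmett, *The Random-Cluster Model* (Springer, 2006), Chaps. 1 and 3.

[14] R. Meester and R. Roy, *Continuum Percolation* (Cambridge, 1996), Chap. 3; M. D. Penrose and A. Pisztora, Adv. Appl. Probab. **28**, 29 (1996); M. D. Penrose, *Random Geometric Graphs* (Oxford, 2003), Chap. 10.

[15] I. Benjamini, R. Pemantle and Y. Peres, Ann. Probab. **26**, 1198 (1998).

[16] T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971); F. Dunlop, Commun. Math. Phys. **69**, 81 (1979).

The form used here follows by their method. Write $\mathbf S=(1-\zeta\omega,\ \zeta+\omega,\ i(\omega-\zeta))/(1+\zeta\omega)$ with $\omega=\bar\zeta$. Replace each Boltzmann factor $e^X$ by $(1+X/n)^n$, clear denominators, and treat $\zeta,\omega$ as independent. For large $n$, no factor vanishes when all variables lie in the open unit disc.

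For a bond, a zero would make the cross-ratio of $\zeta_i,\zeta_j,-1/\omega_i,-1/\omega_j$ negative. Two points inside the disc would then interlace on a circle with two points outside, which is impossible.

For a field, the Grace–Walsh–Szegő theorem reduces the question to $\zeta=\omega=\tan(\psi/2)$ with $|\mathrm{Re}\,\psi|<\pi/2$. A zero requires $h^+e^{-i\psi}+h^-e^{i\psi}=-2n$, where $h^\pm=h^1\pm ih^2$. This is impossible for large $n$, because the two terms have a fixed product and arguments bounded away from $\pi$.

Integration over each sphere amounts to polarization followed by Asano contractions. Hurwitz's theorem completes the argument.

[17] D. E. Amos, Math. Comp. **28**, 239 (1974), gives $I_1(\kappa)/I_0(\kappa)\ge\kappa/(1+\sqrt{1+\kappa^2})\ge1-1/\kappa$.

[18] A. Messager, S. Miracle-Solé and C. Pfister, Commun. Math. Phys. **58**, 19 (1978).

[19] R. Li, arXiv:2612.44513.
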